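\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\One}{\mathbf{1}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pe}{\mathbf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Bn}{\mathcal{B}}

\newtheorem{theo}{\sc Theorem}[section]
\newtheorem{lemm}[theo]{\sc Lemma}

\begin{document}

\title[The $-7/2$ Law in Burgers Turbulence]{The $-7/2$ Law for Velocity Gradients in White-Forced Burgers Turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the stationary solution of the equation
$$
u_t+uu_x-\nu u_{xx}=\eta,\qquad x\in S^1,
$$
where $\eta$ is any nonzero centred Gaussian force which is white in time and is smooth, homogeneous and of zero mean in space. We prove that as $\nu\to0$ the law of $u_x$ converges to a law with a continuous density $Q$, and that
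$$
Q(\xi)\sim C_-|\xi|^{-7/2}\ \ (\xi\to-\infty),\qquad
Q(\xi)\sim C_+\,\xi\, e^{-\xi^3/3B}\ \ (\xi\to+\infty).
$$
Here $0<C_\pm<\infty$ and $B$ is explicit. The first relation was conjectured by E, Khanin, Mazel and Sinai in 1997. We make no assumption on the formation of shocks.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The randomly forced Burgers equation
\begin{equation}\label{Bur}
u_t+uu_x-\nu u_{xx}=\eta,\qquad x\in S^1=\R/\Z,
\end{equation}
has long served as a test for statistical theories of turbulence. We take $\eta$ to be Gaussian, white in time, and smooth and homogeneous in space.

In \cite{Bor}, Boritchev found the order of magnitude, as $\nu\to0$, of the Sobolev norms, the structure functions and the energy spectrum; see also the book \cite{BoKu}. In particular, $\E|u_x|^p$ is of order $\nu^{1-p}$ for $p\ge1$. For $p>1$ these moments are carried by shock layers of width $\nu$, so they do not describe the gradient at a typical point. The limiting density $Q$ of this gradient was the subject of a long controversy, surveyed in \cite{BK}. The competing theories agree on the form
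$$
Q(\xi)\sim C_-|\xi|^{-\alpha}\ \ (\xi\to-\infty),\qquad
Q(\xi)\sim C_+\xi^{\alpha'}e^{-\xi^3/3B}\ \ (\xi\to+\infty),
$$
but not on the exponents. Polyakov \cite{Pol} obtained $(\alpha,\alpha')=(5/2,1/2)$ from an operator product expansion, and Gotoh and Kraichnan \cite{GK} obtained $(3,1)$. Instanton calculus \cite{GM} gives the cubic exponential.

E, Khanin, Mazel and Sinai \cite{EKMS1} observed that large negative gradients occur near \emph{preshocks}, the points where shocks are born. Their argument gives $\alpha\le7/2$, and they conjectured equality. E and Vanden Eijnden \cite{EV1,EV2} deduced $\alpha>3$ from a master equation. They reached $\alpha=7/2$ by a calculation which assumes that shocks are born with zero amplitude at isolated preshocks. Bec \cite{Bec} confirmed this value numerically and gave a formal expression for $C_-$. For the unforced equation, which is explicitly solvable, the exponent was derived by Bec and Frisch \cite{BF}.

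As explained in \cite{Bec}, the obstacle in the forced case is that preshocks might cluster. Under a nondegeneracy condition, the stationary inviscid solution is known to be piecewise smooth \cite{EKMS2}. However, this is an almost sure statement, whereas $C_-$ is an expectation. It involves higher derivatives of the solution, which depend on the whole past of the force.

In this paper we prove that $\alpha=7/2$ and $\alpha'=1$ for every nonzero force of the above type. We also prove that the limit $\nu\to0$ commutes with taking the gradient at a typical point, which is the identity (1.5) proposed in \cite{EV2}. The results concern the classical nonlinearity $uu_x$, and $\nu$ is sent to $0$ before $|\xi|$ is sent to infinity.

Section~\ref{nota} contains the setup and Section~\ref{results} the statements. In Section~\ref{past} we obtain a fourth-order expansion of the stationary velocity potential, with a moment bound on the remainder. There we use shear invariance, a standard tool for this equation \cite{BCK}, and the idea that linear perturbations make a minimum of the action nondegenerate, used for kicked forces in \cite{KZ}. In Section~\ref{pre} we make the preshock mechanism of \cite{EKMS1} quantitative. Section~\ref{dens} treats the density and the inviscid limit. It uses an inequality which corresponds to the master equation of \cite{EV2}.

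\section{Notation and setup}\label{nota}

\subsection{Agreements}

The letters $C,c$ denote positive constants depending only on the law of the force, unless we say otherwise. The symbol $C_\omega$ denotes an almost surely finite random constant. The relation $X\sim Y$ means that $X/Y\to1$. We write $\E[X;A]=\E(X\One_A)$ and $g^\pm=\max(\pm g,0)$.

Functions on $S^1$ are regarded as periodic functions on $\R$, and paths are real-valued. We denote $L_p$ norms by $|\cdot|_p$. For a path $h\in H^1(I)$ we put
$$
\|h\|=\|h\|_I=|h|_\infty+|\dot h|_2 .
$$

\subsection{Random setting}

The force is $\eta=\partial_tF_x$, where
$$
F(t,x)=\sum_{k\ge1}b_k\big(w_k(t)\cos2\pi kx+w_{-k}(t)\sin2\pi kx\big),\qquad t\in\R .
$$
The $w_k$ are independent two-sided standard Wiener processes. The real numbers $b_k$ decay faster than any power of $k$ and are not all zero. We set
$$
B=\frac12\sum_{k\ge1}b_k^2(2\pi k)^4 .
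$$
Let $\F_t$ be generated by the increments of $F$ before time $t$.

If $G(t,x)$ is continuous in $t$ with values in smooth functions of $x$, and $h\in H^1(s,t)$, we define
\begin{equation}\label{int}
\int_s^tG(dr,h)=G(t,h(t))-G(s,h(s))-\int_s^tG_x(r,h(r))\dot h(r)\,dr .
\end{equation}
This integral depends only on the time increments of $G$. For $G=F$ and adapted $h$ it is the It\^o integral. Integrals with respect to a continuous function of time are also defined by parts.

\subsection{Preliminaries}

We use the following known facts.

\textbf{(P1)} \cite{Sin}, \cite[Sections 3, 4, 8]{EKMS2}. For $\nu\in[0,1]$, equation (\ref{Bur}) has a unique stationary solution $u^\nu(t,x)$, $t\in\R$, with zero space mean. For $\nu=0$ we mean the entropy solution, and we denote it by $u$. The function $u^\nu(t)$ is $\F_t$-measurable. The joint law of the solutions and of $\eta$ is invariant under translations in $t$ and $x$. For each $t$, almost surely $u^\nu(t)\to u(t)$ in $L_1$ as $\nu\to0$ along any given sequence.

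\textbf{(P2)} \cite[proof of Theorem 3.1]{Bor}. For $\nu\in[0,1]$, on $[t,t+1]\times S^1$ both $u^\nu_x$ and $|u^\nu|$ are bounded from above by
$$
C\Big(1+\max_{s\in[t-1,t+1]}|F(s)-F(t-1)|_{C^4}\Big).
$$
For $\nu=0$ the first bound holds in the sense of distributions. Thus $u(t)$ has bounded variation. By homogeneity, the classical derivative $u_x(t,x)$ exists almost surely at any given point, and $\E|u_x|<\infty$. From now on $u_x$ denotes this derivative.

\textbf{(P3)} \cite[Sections 2, 3]{EKMS2}. Define the action by
$$
A_{s,t}(\chi)=\frac12\int_s^t\dot\chi^2\,dr+\int_s^tF(dr,\chi).
$$
There is a primitive $\psi(t,\cdot)$ of $u(t,\cdot)$ such that for all $s<t$,
$$
\psi(t,x)=\min_{\chi(t)=x}\big(\psi(s,\chi(s))+A_{s,t}(\chi)\big).
$$
A path attaining this minimum is called a \emph{minimiser} on $[s,t]$. It is a \emph{characteristic}, i.e. a $C^1$ solution of $d\dot\chi=F_x(dr,\chi)$. For $s\le r<t$, the function $u(r)$ is continuous at $\chi(r)$ and takes there the value $\dot\chi(r)$. At the final time, $u(t,x+)\le\dot\chi(t)\le u(t,x-)$. Characteristics define a flow of smooth diffeomorphisms of the plane $(\chi,\dot\chi)$. In particular, distinct minimisers can meet only at the final time.

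\subsection{The frame of a fluid particle}

Let $\gamma(t)$, $t\in\R$, be the characteristic with $\gamma(0)=0$ and $\dot\gamma(0)=u(0,0)$. Almost surely it is a minimiser on every interval $[-T,0]$. For $t>0$ we introduce the \emph{survival event}
$$
S_t=\{\gamma\text{ is a minimiser on }[0,t]\}.
$$
The force potential seen from $\gamma$ is $\tilde F(t,z)=\int_0^tF(ds,\gamma+z)$. We put
\begin{gather*}
R(t,z)=\tilde F(t,z)-\tilde F(t,0)-z\tilde F_z(t,0),\qquad
\beta_m(t)=\partial_z^m\tilde F(t,0),\qquad \beta=\beta_2,\\
\Psi_t(z)=\psi(t,\gamma(t)+z)-\psi(t,\gamma(t))-\dot\gamma(t)z,\qquad \Psi=\Psi_0,\\
\A_I(h)=\frac12\int_I\dot h^2\,dt+\int_IR(dt,h).
\end{gather*}
For $t\ge0$, passing from $F$ to $\tilde F$ rotates each pair $(dw_k,dw_{-k})$ through an adapted angle. By L\'evy's theorem, $(\tilde F(t))_{t\ge0}$ has the same law as $(F(t))_{t\ge0}$ and is independent of $\F_0$. In particular, for $t\geq0$ the process $\beta$ is a Wiener process of variance $2Bt$.

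Since $d\dot\gamma=d\beta_1$, integration by parts gives
$$
A_{s,t}(\gamma+h)-A_{s,t}(\gamma)=[\dot\gamma h]_s^t+\A_{[s,t]}(h).
$$
Consequently,
\begin{gather}
\Psi(z)=\min_{h(0)=z}\big(\Psi_{-T}(h(-T))+\A_{[-T,0]}(h)\big),\label{back}\\
S_t=\big\{\Psi(h(0))+\A_{[0,t]}(h)\ge0\text{ whenever }h(t)=0\big\}.\label{surv}
\end{gather}
Write $[\tilde F]_I=\max_{s,t\in I}|\tilde F(t)-\tilde F(s)|_{C^5}$. For $|I|\le2$, $2\le l\le5$ and all $h\in H^1(I)$, Taylor's formula and (\ref{int}) give
\begin{equation}\label{Tay}
\Big|\int_IR(dt,h)-\sum_{2\le m<l}\frac1{m!}\int_Ih^m\,d\beta_m\Big|
\le C[\tilde F]_I\,|h|_\infty^{l-1}\|h\|_I .
\end{equation}
This estimate is deterministic, and holds for any potential in place of $\tilde F$.

Put $\xi_0=u_x(0,0)$. The \emph{Jacobi field} $J(t)$, $t\in\R$, is defined by
$$
d\dot J=J\,d\beta,\qquad J(0)=1,\quad \dot J(0)=\xi_0 .
$$
In terms of $p=\dot J-\beta J$, this is the linear system
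\begin{equation}\label{lin}
\dot J=\beta J+p,\qquad \dot p=-\beta^2J-\beta p .
\end{equation}
Thus $J$ is $C^1$ and its zeros are simple. Let $\tau\in(0,\infty]$ be its first positive zero. Where $J\ne0$, the function $\xi=\dot J/J$ satisfies
\begin{equation}\label{Ric}
d\xi=-\xi^2dt+d\beta .
\end{equation}

\section{Main results}\label{results}

The law of $u_x(t,x)$ does not depend on $(t,x)$, so it is the law of $\xi_0$.

\begin{theo}\label{main}
This law has a continuous density $Q$, and there are constants $C_\pm\in(0,\infty)$ such that
\begin{align}
Q(\xi)&\sim C_-|\xi|^{-7/2},&&\xi\to-\infty,\label{left}\\
Q(\xi)&\sim C_+\,\xi\,e^{-\xi^3/3B},&&\xi\to+\infty.\label{right}
\end{align}
In particular, for $p>0$ the moment $\E|u_x|^p$ is finite if and only if $p<5/2$.
\end{theo}

\begin{theo}\label{visc}
For every $(t,x)$, $u^\nu_x(t,x)\to u_x(t,x)$ in probability as $\nu\to0$. Consequently,
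$$
\lim_{\lambda\to\infty}\ \lim_{\nu\to0}\ \lambda^{5/2}\,\Pe\big(u^\nu_x(t,x)<-\lambda\big)=\frac25\,C_- .
$$
\end{theo}

The exponent arises as follows. At time $\tau-r$, the gradient along $\gamma$ is close to $-1/r$, and the particle carries a Lebesgue weight $J$ of order $r$. We show that its conditional probability of not having entered a shock is $(\Lambda+o(1))\sqrt r$. Hence $\Pe(u_x<-\lambda)$ behaves as $\int_0^{1/\lambda}r^{3/2}dr$. The main task is to find an integrable bound which justifies averaging this relation. It is provided by Theorem~\ref{jet} and Lemma~\ref{upper}.

\section{Estimates near a typical point}\label{past}

For $n\ge1$ put $\Delta_n=[-n,-n+1]$. By (P2) and (\ref{int}), for a suitable $C$ the random variable
$$
K_n=C\Big(1+\max_{t\in[-n-1,-n+1]}|F(t)-F(-n-1)|_{C^6}\Big)^2\ge1
$$
is an upper bound for $[\tilde F]_{\Delta_n}$, and for $u^\nu_x$, $|u^\nu|$ and $|\dot\gamma|$ at times in $\Delta_n$. The $K_n$ are identically distributed and have all moments finite. Hence $K_n\le C_\omega n$.

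\subsection{Upper estimates}

We first relate the past of a typical point to the future of a typical particle.

\begin{lemm}\label{EL}
For $T>0$ and any Borel function $G\ge0$ on $\R^2$,
$$
\E\,G(\xi_0,J(-T))=\E\big[J(T)\,G(\xi(T),1/J(T));\ S_T,\ T<\tau\big].
$$
Moreover, almost surely $J>0$ on $(-\infty,0]$.
\end{lemm}

\textbf{Proof.} Fix $\omega$. Let $\Sigma$ be the closed periodic set of starting points of minimisers on $[0,T]$. For $y\in\Sigma$, let $X_t(y)$ be the minimiser starting at $y$, whose initial velocity is $u(0,y)$. By (P3), $X_t$ is nondecreasing on $\Sigma$ and $X_T(\Sigma)=\R$. By (P2) and Gronwall's lemma, $X_T$ is Lipschitz. So it extends to a Lipschitz map which is constant on each gap of $\Sigma$ and satisfies $X_T(y+1)=X_T(y)+1$.

Almost every $y\in\Sigma$ is a non-isolated point of $\Sigma$ at which $u(0)$ is differentiable. At such a point the derivative of $(X_t,\dot X_t)$ along $\Sigma$ is $(J^y(t),\dot J^y(t))$, where $J^y$ is the Jacobi field of the particle starting at $y$. Therefore $X_T$ maps the measure $J^y(T)\One_\Sigma(y)\,dy$ on $S^1$ to the Lebesgue measure.

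For almost every $y$ with respect to the former measure, $J^y(T)>0$ and $u(T)$ is differentiable at $x=X_T(y)$. Monotonicity gives $J^y\ge0$ on $[0,T]$, and then $J^y>0$ there because zeros are simple. For $y'\in\Sigma$, the velocity $\dot X_T(y')$ lies between the one-sided limits of $u(T)$ at $X_T(y')$. Letting $y'\to y$, we get $u_x(T,x)=\dot J^y(T)/J^y(T)$. Hence the Jacobi field based at $(T,x)$ is $J^y/J^y(T)$.

Changing variables, taking expectations and using translation invariance, we obtain the formula. It shows that $J(-T)>0$ almost surely for each $T$. Since zeros are simple, the last assertion follows. \qed

\medskip
In particular, for Borel $g\ge0$ and $t>0$,
\begin{equation}\label{rep}
\E\,g(\xi_0)=\E\big[J(t)g(\xi(t));\ S_t,\ t<\tau\big].
\end{equation}

\begin{lemm}\label{cube}
For $T>0$ we have $\E\big(J(-T)^3/(1+\xi_0^2)\big)\le Ce^{-cT}$.
\end{lemm}

\textbf{Proof.} Consider
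$$
V(\xi)=\frac1B\int_\xi^\infty e^{(\xi^3-y^3)/3B}(2+\arctan y)\,dy .
$$
This function is positive, and $\xi^2V(\xi)\to2\pm\pi/2$ as $\xi\to\pm\infty$. So it lies between two positive multiples of $(1+\xi^2)^{-1}$. Differentiating the identity $BV'-\xi^2V=-2-\arctan\xi$, we find
$$
BV''-\xi^2V'-2\xi V=-(1+\xi^2)^{-1}\le-cV .
$$
By (\ref{Ric}) and It\^o's formula, $e^{ct}J(t)^{-2}V(\xi(t))$ is a nonnegative local supermartingale on $[0,\tau)$. Lemma~\ref{EL} and Fatou's lemma give
$$
\E\big(J(-T)^3V(\xi_0)\big)\le\E\big[J(T)^{-2}V(\xi(T));\ T<\tau\big]\le e^{-cT}\,\E V(\xi_0).\qed
$$

\begin{lemm}\label{decay}
We have $K_n|J|_{C^1(\Delta_n)}\le C_\omega e^{-cn}$. The random variable $M=\sum_{n\ge1}K_n\|J\|_{\Delta_n}^4$ satisfies
\begin{equation}\label{mom}
\sqrt M\,(1+\xi_0^2)^{-2/3}\in L_{5/4}(\Pe).
\end{equation}
\end{lemm}

\textbf{Proof.} All maxima below are over $\Delta_n$. Consider a subinterval of length $1/(2K_n)$. Integrating $d\dot J=J\,d\beta$ by parts, we see that the oscillation of $\dot J$ on it is at most $K_n\max J+\frac12\max|\dot J|$. Since $J>0$, at some point of the subinterval $|\dot J|\le2K_n\max J$. Hence $\max|\dot J|\le6K_n\max J$. It follows that
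$$
|J|_{C^1(\Delta_n)}\le CK_n^{4/3}Y_n^{1/3},\qquad Y_n=\int_{\Delta_n}J^3dt .
$$
By Lemma~\ref{cube}, $\E\big(Y_n/(1+\xi_0^2)\big)\le Ce^{-cn}$. The first assertion follows by the Borel--Cantelli lemma. The second follows from $\sqrt M\le C\sum K_n^4Y_n^{2/3}$ and the inequalities of Minkowski and H\"older. \qed

\subsection{Lower estimates}

For an integer $N\ge1$ and $h\in H^1(-N,0)$, put
$$
\En_N(h)=\Psi_{-N}(h(-N))+\A_{[-N,0]}(h).
$$
By (\ref{back}), this functional is nonnegative when $h(0)=0$. We show that it is coercive, with a loss which is only polynomial in time.

\begin{lemm}\label{coer}
For all $N\ge n\ge1$ and all $g\in H^1(-N,0)$ with $g(0)=0$,
$$
\|g\|_{\Delta_n}^2\le C_\omega\,n^{10}\,\En_N(g).
$$
\end{lemm}

\textbf{Proof.} \textbf{Step 1.} Fix $T>0$ and set
$$
U(y)=\psi(-T,y)+\min\{A_{-T,0}(\chi):\ \chi(-T)=y,\ \chi(0)=0\}.
$$
This function is continuous and grows quadratically. Let $Y(\theta)$ be the largest minimum point of $U(y)-\theta y$. Then $Y$ is nondecreasing.

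The substitution $\chi(t)=\chi'(t)-\theta t$ shows that, up to an additive constant, $U(y+T\theta)-\theta y$ is the function $U(y)$ built from the data
$$
u(-T,\cdot+T\theta)\quad\text{and}\quad F^\theta(t,x)=\int_{-T}^tF(ds,x-\theta s).
$$
These two objects are independent, and their laws do not depend on $\theta$. So $Y(\theta)-T\theta$ is a stationary process in $\theta$. In particular, for $\theta>0$,
$$
\E\big(Y(\theta)-Y(-\theta)\big)=\int_\R\big(\Pe(Y(\theta)>y)-\Pe(Y(-\theta)>y)\big)dy=2T\theta .
$$
Apply the Hardy--Littlewood maximal inequality to the measure $dY$. The set of $\theta\in[-a,a]$ such that $(Y(\theta+\delta)-Y(\theta))/\delta>\lambda$ for some $0<|\delta|<a$ has measure at most $C(Y(2a)-Y(-2a))/\lambda$. We take expectations, use stationarity and let $a\to\infty$. For
$$
\Theta_T=\sup_{\theta\ne0}\frac{Y(\theta)-Y(0)}\theta
$$
we obtain $\Pe(\Theta_T>\lambda)\le CT/\lambda$. Thus $\E\sqrt{\Theta_T}\le C\sqrt T$.

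The concave function $\theta\mapsto\min_y(U(y)-\theta y)$ has derivative $-Y$ almost everywhere. Therefore, for all $y$ and $\theta$,
$$
U(y)-\theta y\ge\min U-\theta Y(0)-\Theta_T\theta^2/2 .
$$
Optimising in $\theta$, we get $(y-Y(0))^2\le2\Theta_T(U(y)-\min U)$. In particular $Y(0)=\gamma(-T)$. For $T\le N$, (P3) gives $U(\gamma(-T)+g(-T))-\min U\le\En_N(g)$, and so
$$
g(-T)^2\le2\Theta_T\,\En_N(g).
$$
The series $\sum n^{-2}\int_{n-1}^n\sqrt{\Theta_T}\,dT$ has finite expectation. Hence
\begin{equation}\label{L1}
\Big(\int_{\Delta_n}|g|\,dt\Big)^2\le C_\omega n^4\En_N(g).
\end{equation}

\textbf{Step 2.} Now all norms are taken on $\Delta_n$. Let $\bar g$ be obtained from $g$ by affine interpolation on $\Delta_n$. Since $\En_N(\bar g)\ge0$, estimate (\ref{Tay}) with $l=2$ gives
$$
\En_N(g)\ge\A_{\Delta_n}(g)-\A_{\Delta_n}(\bar g)\ge\tfrac12|\dot g|_2^2-CK_n|g|_\infty\|g\| .
$$
Thus $\|g\|^2\le C\En_N(g)+CK_n^2|g|_\infty^2$. Using $|g|_\infty\le C|g|_1^{1/3}\|g\|^{2/3}$ and Young's inequality, we get $\|g\|^2\le C\En_N(g)+CK_n^6|g|_1^2$. It remains to apply (\ref{L1}). \qed

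\subsection{Expansion of the potential}

We use the following theorem of Marcinkiewicz and Zygmund (\cite{MZ}; see \cite[Chapter XI, \S4]{Zyg}). Suppose that for each $x$ in a measurable set, a continuous function $f(x+z)$ equals a cubic polynomial in $z$ plus $O(z^4)$ as $z\to0$. Then for almost every $x$ in this set, it equals a quartic polynomial plus $o(z^4)$.

\begin{theo}\label{jet}
There are $\F_0$-measurable random variables $a_3,a_4$ such that almost surely
\begin{align}
\Psi(z)&\le\tfrac12\xi_0z^2+a_3z^3+CMz^4,&&z\in\R,\label{jet1}\\
\Psi(z)&=\tfrac12\xi_0z^2+a_3z^3+a_4z^4+o(z^4),&&z\to0.\label{jet2}
\end{align}
\end{theo}

\textbf{Proof.} Put $a_3=\frac16\int_{-\infty}^0J^3d\beta_3$. This integral converges by Lemma~\ref{decay}. We have $\int\dot J^2dt+\int J^2d\beta=[J\dot J]$ on any interval. Summing (\ref{Tay}) with $l=4$ over the $\Delta_n$, we obtain
\begin{equation}\label{AJ}
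\Big|\lim_{N\to\infty}\A_{[-N,0]}(zJ)-\tfrac12\xi_0z^2-a_3z^3\Big|\le CMz^4 .
\end{equation}
The function $\Psi_{-N}$ is $2K_N$-Lipschitz, so $\Psi_{-N}(zJ(-N))\to0$. Taking $h=zJ$ in (\ref{back}), we get (\ref{jet1}).

For a lower bound, write any competitor in (\ref{back}) as $zJ+g$ with $g(0)=0$. Let $R_3(t,z)=R(t,z)-\beta(t)z^2/2$. By the Jacobi equation,
\begin{align*}
\En_N(zJ+g)&-\A_{[-N,0]}(zJ)-\En_N(g)\\
={}&\Psi_{-N}\big(zJ(-N)+g(-N)\big)-\Psi_{-N}(g(-N))-z\dot J(-N)g(-N)\\
&+\int_{-N}^0\big(R_3(dt,zJ+g)-R_3(dt,zJ)-R_3(dt,g)\big).
\end{align*}
On $\Delta_n$ we may subtract $R_3(-n,\cdot)$ from $R_3$. Then the function $R_3(t,a+b)-R_3(t,a)-R_3(t,b)$ vanishes when $ab=0$, and its mixed derivative in $a,b$ is bounded by $K_n(|a|+|b|)$. By (\ref{int}), the contribution of $\Delta_n$ to the last integral is at most
$$
CK_n\|zJ\|_{\Delta_n}\|g\|_{\Delta_n}\big(\|zJ\|_{\Delta_n}+\|g\|_{\Delta_n}\big)
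$$
in absolute value. Put $E=\En_N(g)\ge0$. By Lemmas~\ref{decay} and~\ref{coer}, for $|z|\le1$,
$$
\En_N(zJ+g)\ge\A_{[-N,0]}(zJ)+E-C_\omega\big(e^{-cN}(1+E)+z^2\sqrt E+|z|E\big).
$$
For small $z$ and large $N$, the right-hand side is at least
$$
\A_{[-N,0]}(zJ)-C_\omega z^4-C_\omega e^{-cN}.
$$
We minimise over $g$, let $N\to\infty$ and use (\ref{AJ}). Together with (\ref{jet1}), this gives $\Psi(z)=\frac12\xi_0z^2+a_3z^3+O(z^4)$ almost surely.

By homogeneity and Fubini's theorem, almost surely $\psi(0,\cdot)$ has such an expansion at almost every point. The Marcinkiewicz--Zygmund theorem and a second use of homogeneity give (\ref{jet2}). \qed

\medskip
Since $\Psi$ is Lipschitz, almost surely there is a number $C_*$ such that for all $z\in\R$,
\begin{equation}\label{good}
|\xi_0|+|a_3|\le C_*,\quad|\Psi(z)|\le C_*z^2,\quad
\big|\Psi(z)-\tfrac12\xi_0z^2-a_3z^3\big|\le C_*z^4 .
\end{equation}
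We fix a nonrandom $C_*$ for which (\ref{good}) holds on an event $\Omega_*\in\F_0$ of positive probability.

\section{Estimates near a preshock}\label{pre}

\subsection{Setting and definitions}

In this section time runs over $[0,2]$. Choose $k$ with $b_k\ne0$ and put $\kappa=2\pi k$. Splitting the coefficient of $\sin\kappa z$ in $\tilde F$ into a Brownian bridge and a linear function, we write
$$
\tilde F(t,z)=\tilde F^0(t,z)-\zeta\,t\sin\kappa z .
$$
Here $\zeta$ has a centred Gaussian density $\rho$ and is independent of $\mathcal G=\sigma(\F_0,\tilde F^0)$. The superscript $0$ marks quantities built from $\tilde F^0$. Since the sine is odd, $\beta$ is $\mathcal G$-measurable, and so are $J$, $\xi$ and $\min(\tau,2)$.

Let $H_t$ be the space of $h\in H^1(0,2)$ which vanish on $[t,2]$. For $h\in H_2$ put
\begin{gather*}
\En^\zeta(h)=\Psi(h(0))+\A^0_{[0,2]}(h)+\zeta\Bn(h),\qquad
\Bn(h)=\int_0^2(\kappa h-\sin\kappa h)\,ds,\\
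I_t=\{\zeta\in\R:\ \En^\zeta\ge0\text{ on }H_t\},\qquad
\pi_t=\int_{I_t}\rho(\zeta)\,d\zeta .
\end{gather*}
By (\ref{surv}), $\pi_t=\Pe(S_t\,|\,\mathcal G)$. We also set
$$
K=1+\max_{t\in[0,2]}|\tilde F^0(t)|_{C^5},\qquad Z=(2+|\xi_0|)e^K .
$$
By Fernique's theorem, $e^K$ has all moments finite.

\begin{lemm}\label{elem}
On $[0,2]$ we have
$$
Z^{-C}\le|J|+|\dot J|\le e^{CK}(1+|\xi_0|)\le Z^C .
$$
For $\lambda>0$, the set $\{0\le t<\min(\tau,2):\xi(t)<-\lambda\}$ has measure at most $8K/\lambda$. If $\tau>1$, then $\xi_0>-4K$.
\end{lemm}

\textbf{Proof.} By (\ref{lin}), the logarithmic derivative of $K|J|+|p|$ is at most $2K$ in absolute value. This proves the first assertion.

Suppose that $\xi(t_0)\le-\lambda\le-4K$. By (\ref{Ric}), the function $y=\xi-\beta+\beta(t_0)$ satisfies $\dot y=-\xi^2$. For $t\ge t_0$ we thus have $y\le-\lambda$ and $|\xi-y|\le2K\le|y|/2$, so $\dot y\le-y^2/4$. Hence $\min(\tau,2)\le t_0+4/\lambda$. This proves the third assertion, and the second one for $\lambda\ge4K$. For $\lambda<4K$ the second assertion is trivial. \qed

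\medskip
The second variation of the action is the quadratic form
$$
q_t(h)=\xi_0h(0)^2+\int_0^t\dot h^2ds+\int_0^th^2d\beta,\qquad h\in H^1(0,t).
$$
On $H_t$ we denote it simply by $q$. The associated bilinear form satisfies $q_t(J,g)=\dot J(t)g(t)$. If $t<\tau$ and $\xi(t)<0$, we define
$$
r=r(t)=-\frac1{\xi(t)},\qquad
\phi_t=\frac{J-J(t)}{|\dot J(t)|}\,\One_{[0,t]}\in H_t .
$$
Since $\phi_t=J/|\dot J(t)|-r$ on $[0,t]$, we get
\begin{equation}\label{qphi}
q(\phi_t)=r+r^2(\xi_0+\beta(t)),\qquad q(\phi_t,g)=-r\,q_t(1,g)\quad(g\in H_t).
\end{equation}
The cubic term of $\En^\zeta$ is
$$
P_3^\zeta(h)=a_3h(0)^3+\frac16\int h^3d\beta_3^0+\frac{\zeta\kappa^3}6\int h^3ds .
$$

\subsection{Upper estimate}

\begin{lemm}\label{upper}
If $t\in[1,2]$, $t<\tau$ and $\xi(t)<0$, then $\pi_t\le Z^C\sqrt{(1+M)\,r}$.
\end{lemm}

\textbf{Proof.} Since $\pi_t\le1$, we may assume that $r\le Z^{-C'}$, with $C'$ as large as we need. As $r\le1$, Lemma~\ref{elem} gives $Z^{-C}\le|\dot J(t)|\le Z^C$, and so $\|\phi_t\|\le Z^C$. Since $J(0)=1$, $J>0$ and $|\dot J|\le Z^C$, we also have $\int_0^tJ^3ds\ge Z^{-C}$. These constants do not depend on $C'$. For $C'$ large it follows that
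$$
q(\phi_t)\le2r,\qquad \int\phi_t^3\,ds\ge Z^{-C}.
$$
Thus $\zeta\mapsto P_3^\zeta(\phi_t)$ is affine with slope at least $Z^{-C}$. By (\ref{jet1}) and (\ref{Tay}), for all real $z$,
$$
\En^\zeta(z\phi_t)\le rz^2+P_3^\zeta(\phi_t)z^3+Z^C(1+M+|\zeta|)z^4 .
$$
If $\zeta\in I_t$, this polynomial is nonnegative, whence
$$
|P_3^\zeta(\phi_t)|\le Z^C\sqrt{r(1+M+|\zeta|)} .
$$
Therefore $I_t\cap[n,n+1]$ has measure at most $Z^C\sqrt{r(1+M)(2+|n|)}$. We multiply by $\max_{[n,n+1]}\rho$ and sum over $n\in\Z$. \qed

\subsection{Exact asymptotics}

In this subsection we fix the $\mathcal G$-measurable data, with $\tau<2$. Constants may depend on these data. As $t\uparrow\tau$, we have $r\sim\tau-t$. Put
$$
j=\frac{J\One_{[0,\tau]}}{|\dot J(\tau)|}\in H_\tau,\qquad \mu=\frac{\kappa^3}6\int j^3ds>0 .
$$
Let $\zeta_0$ be the unique number with $P_3^{\zeta_0}(j)=0$, and write $\En=\En^{\zeta_0}$, $P_3=P_3^{\zeta_0}$. We use the same symbol $P_3$ for the associated symmetric trilinear form. By (\ref{jet2}) and (\ref{Tay}),
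\begin{equation}\label{exp0}
\En(h)=\tfrac12q(h)+P_3(h)+P_4(h)+o(\|h\|^4),\qquad\|h\|\to0,
\end{equation}
where $P_4(h)=a_4h(0)^4+\frac1{24}\int h^4d\beta_4$.

The form $q$ is coercive on $H^1_0(0,\tau)=\{g\in H_\tau:g(0)=0\}$. Indeed, for $t<\tau$ and $h\in H_t$, integrating $d(\xi h^2)$ gives $q(h)=\int(\dot h-\xi h)^2ds$. The union of these $H_t$ is dense in $H_\tau$, so by Fatou's lemma $q(h)\ge\int_0^\tau(\dot h-\xi h)^2ds$ on $H_\tau$. Thus $q$ is positive definite on $H^1_0(0,\tau)$. It differs from $\int\dot h^2ds$ by a weakly continuous form, so it is coercive there.

Consequently the minimum
$$
D=P_4(j)+\min_{g\in H^1_0(0,\tau)}\big(\tfrac12q(g)+3P_3(j,j,g)\big)
$$
is attained at some $g_*$. Since $q(j,\cdot)=0$ on $H_\tau$, we have
\begin{equation}\label{Ddef}
\En(zj+z^2g_*)=Dz^4+o(z^4),\qquad z\to0 .
\end{equation}

\begin{lemm}\label{limit}
The limit $\Lambda=\lim_{t\uparrow\tau}\pi_t/\sqrt{\tau-t}$ exists and is finite. It is positive if for some $c>0$,
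\begin{equation}\label{strict}
\En(h)\ge c\min(\|h\|^2,\|h\|^4),\qquad h\in H_\tau .
\end{equation}
\end{lemm}

\textbf{Proof.} \textbf{Step 1: the endpoints of $I_t$.} By (\ref{int}), we have $\En^\zeta(h)=\En^\zeta(h^+)+\En^\zeta(-h^-)$. Moreover, $\kappa z-\sin\kappa z$ has the sign of $z$. Hence
$$
I_t=[\zeta_0-\theta_+(t),\ \zeta_0+\theta_-(t)],\qquad
\theta_\pm(t)=\inf_{h\in H_t\setminus\{0\},\ \pm h\ge0}\frac{\En(h)}{|\Bn(h)|}.
$$
The interval is empty if $\theta_++\theta_-<0$. The functions $\theta_\pm$ are nonincreasing in $t$, with values in $[-\infty,\infty)$.

\textbf{Step 2: a normal form.} For $t$ close to $\tau$, the minimum of $J$ on $[0,t]$ is attained at $t$, so $\phi_t\ge0$. As $t\uparrow\tau$, we have $\phi_t\to j$ in $H^1$. Also $\phi_t$ differs from $(\dot J(\tau)/\dot J(t))\,j$ by $O(r)$ in $W^{1,1}$. Since $P_3$ is a bounded cubic form on $W^{1,1}$ and $P_3(j)=0$, we get $P_3(\phi_t)=O(r)$.

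Write $h\in H_t$ as $z\phi_t+g$, with $g\in H_t$ and $g(0)=0$. Then $\|h\|$ is comparable to $|z|+\|g\|$. By (\ref{qphi}), as $t\uparrow\tau$ and $\|h\|\to0$,
\begin{align*}
q(h)&=rz^2+q(g)+O(r^2z^2+r|z|\,\|g\|),\\
P_3(h)&=3z^2P_3(j,j,g)+o(z^2\|g\|)+O(r|z|^3+|z|\,\|g\|^2+\|g\|^3),\\
P_4(h)&=(P_4(j)+o(1))z^4+O(|z|^3\|g\|+\|g\|^4).
\end{align*}
Substituting in (\ref{exp0}) and completing the square, we obtain
\begin{equation}\label{nf}
\En(h)=\tfrac12rz^2+Dz^4+\tfrac12q(g-z^2g_*)+o\big(rz^2+z^4+\|g\|^2\big).
\end{equation}
If in addition $\|g\|=O(z^2)$, then $\Bn(h)\sim\mu z^3$.

\textbf{Step 3: an upper bound.} Fix $y>0$ and $g_1\in C_c^\infty(0,\tau)$. Take $z=\pm y\sqrt r$ and $h=z\phi_t+z^2g_1$. For $t$ near $\tau$, this function belongs to $H_t$ and has the sign of $z$. We apply (\ref{nf}) and then let $g_1\to g_*$. This gives
\begin{equation}\label{thup}
\limsup_{t\uparrow\tau}\frac{\theta_\pm(t)}{\sqrt r}
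\le\frac1\mu\inf_{y>0}\Big(\frac1{2y}+Dy\Big)\le\frac{\sqrt{2D^+}}\mu .
\end{equation}
If $D\le0$, it follows that $\Lambda=0$.

Suppose next that $\En$ takes a negative value on $H_\tau$. By density it does so on some $H_t$ with $t<\tau$. Then one of $\theta_\pm$ eventually stays below a negative constant. By (\ref{thup}), $I_t$ is empty for $t$ near $\tau$, and again $\Lambda=0$.

From now on $D>0$ and $\En\ge0$ on $H_\tau$, so that $\theta_\pm\ge0$. We show that $\theta_+/\sqrt r$ converges. The argument for $\theta_-$ is the same.

\textbf{Step 4: $\En(h)=0$ for some nonzero $h\ge0$ in $H_\tau$.} Such an $h$ minimises $\En$, so it is $C^1$ on $[0,\tau]$ by the Euler--Lagrange equation. Put
$$
h_t(s)=h(s)\min\Big(1,\frac{(t-s)^+}{\tau-t}\Big)\in H_t .
$$
The functions $h_t$ and $h$ differ only on $[2t-\tau,\tau]$, where both are $O(r)$ and have bounded derivatives. Hence $\En(h_t)=O(r)$, while $\Bn(h_t)\to\Bn(h)>0$. Thus $\theta_+/\sqrt r\to0$.

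\textbf{Step 5: there is no such $h$.} Along any sequence $t\uparrow\tau$, choose nonzero $h\ge0$ in $H_t$ with $\En(h)\le(\theta_+(t)+r)\Bn(h)$. By (\ref{thup}),
\begin{equation}\label{near}
\En(h)\le C\sqrt r\,\Bn(h).
\end{equation}
Since $\Psi$ is Lipschitz and $R_z$ is bounded, $\En(h)\ge\frac12|\dot h|_2^2-C|\dot h|_2$. Also $\Bn(h)\le C|\dot h|_2$. So our sequence is bounded in $H_\tau$, and $\En(h)\to0$.

All terms of $\En$ except $\frac12|\dot h|_2^2$ are weakly continuous. Hence every weak limit point is a nonnegative zero of $\En$, and so equals $0$. It then follows from $\En(h)\to0$ that $\|h\|\to0$.

Now (\ref{nf}) applies. Since $D>0$ and $q$ is coercive, it gives $\En(h)\ge c(rz^2+z^4+\|g\|^2)$. On the other hand, $\Bn(h)\le C(|z|^3+\|g\|^3)$. So (\ref{near}) yields
$$
rz^2+\|g\|^2\le C\sqrt r\,|z|^3 .
$$
Hence $z\ne0$, $\sqrt r\le C|z|$ and $\|g\|\le Cz^2$. Therefore $\Bn(h)\sim\mu|z|^3$, and by (\ref{nf}),
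$$
\En(h)\ge(1-o(1))\big(\tfrac12rz^2+Dz^4\big)\ge(1-o(1))\sqrt{2Dr}\,|z|^3 .
$$
Together with (\ref{thup}), this shows that $\theta_+/\sqrt r\to\sqrt{2D}/\mu$.

Finally, $\pi_t=(\rho(\zeta_0)+o(1))(\theta_++\theta_-)$, so $\Lambda$ exists. If (\ref{strict}) holds, then $D>0$ by (\ref{Ddef}), and Step 5 applies to both signs. In that case $\Lambda=2\rho(\zeta_0)\sqrt{2D}/\mu>0$. \qed

\subsection{Lower estimate}

\begin{lemm}\label{lower}
We have $\Pe(\tau<1,\ \Lambda>0)>0$.
\end{lemm}

\textbf{Proof.} For $L\ge2$, consider the event on which $\Omega_*$ holds and
$$
\tilde F^0(t,z)=L^2\kappa^{-2}t\cos\kappa z+G(t,z),\qquad\max_{t\in[0,2]}|G(t)|_{C^5}\le1 .
$$
It has positive probability, by independence and because $t\cos\kappa z$ belongs to the Cameron--Martin space of $\tilde F^0$. We show that for large $L$ it implies $\tau<1$ and (\ref{strict}). Constants below do not depend on $L$.

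We pass to the time $s=Lt$, in which all derivatives and norms are now taken. By (\ref{good}) and Gronwall's lemma, $J=\cos s+O(1/L)$ in $C^1[0,2]$. So $L\tau=\pi/2+O(1/L)<2$. The equation defining $\zeta_0$ gives $\zeta_0=O(L)$. For $h\in H_\tau$ we can write
$$
\frac1L\En(h)=\frac12\hat q(h)+\int N(h)\,ds+\frac1L\mathcal R(h).
$$
Here
\begin{gather*}
\hat q(h)=\frac1Lq(h)=\int(\dot h^2-h^2)\,ds+O(\|h\|^2/L),\\
N(z)=\frac{z^2}2+\frac{\cos\kappa z-1}{\kappa^2}\ge c\min(z^2,z^4).
\end{gather*}
The functional $\mathcal R$ consists of the terms coming from $\Psi$, $G$ and $\zeta_0$, with their quadratic parts removed. By (\ref{good}) and (\ref{Tay}), the cubic form $P_3$ is bounded uniformly in $L$, and for all $h\in H_\tau$,
$$
|\mathcal R(h)|\le C\|h\|^2,\qquad|\mathcal R(h)-P_3(h)|\le C\|h\|^4 .
$$

On $[0,L\tau]$ write $h=h(0)J+g$. The function $g$ vanishes at both ends of this interval, whose length is less than $2$. For large $L$, Poincar\'e's inequality gives $\hat q(h)=\hat q(g)\ge c\|g\|^2$. If $\|g\|/\|h\|$ is less than a small absolute constant, then $|h|\ge c\|h\|$ on $[0,1]$. So in all cases
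$$
\frac12\hat q(h)+\int N(h)\,ds\ge c\|g\|^2+c\min(\|h\|^2,\|h\|^4).
$$
Since $P_3(j)=0$, we have $|P_3(h)|\le C\|h\|^2\|g\|$. Considering separately $\|h\|\le1$ and $\|h\|\ge1$, we get
$$
|\mathcal R(h)|\le C\|g\|^2+C\min(\|h\|^2,\|h\|^4).
$$
Thus (\ref{strict}) holds for large $L$, and Lemma~\ref{limit} gives $\Lambda>0$. \qed

\subsection{The tail of the distribution}

\begin{theo}\label{tail}
There is a constant $C_-\in(0,\infty)$ such that
$$
\Pe(\xi_0<-\lambda)\sim\tfrac25\,C_-\lambda^{-5/2},\qquad\lambda\to\infty .
$$
\end{theo}

\textbf{Proof.} For $0\le t_0<t_1\le2$ put
$$
\Gamma_\lambda(t_0,t_1)=\lambda^{5/2}\int_{t_0}^{t_1}J(t)\,\pi_t\,\One\{t<\tau,\ \xi(t)<-\lambda\}\,dt .
$$
We condition (\ref{rep}) on $\mathcal G$ and integrate in $t$. This gives
\begin{equation}\label{avg}
(t_1-t_0)\,\lambda^{5/2}\,\Pe(\xi_0<-\lambda)=\E\,\Gamma_\lambda(t_0,t_1).
\end{equation}
As $t\uparrow\tau$, we have $J(t)\sim|\dot J(\tau)|(\tau-t)$ and $\xi(t)\sim-1/(\tau-t)$, while $\xi$ is bounded on compact subsets of $[0,\tau)$. So by Lemma~\ref{limit}, if $\tau\ne t_1$,
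\begin{equation}\label{ptw}
\lim_{\lambda\to\infty}\Gamma_\lambda(t_0,t_1)=\tfrac25\,|\dot J(\tau)|\,\Lambda\,\One\{t_0<\tau<t_1\}.
\end{equation}

Take $t_0=1$, and choose $t_1\in(1,2)$ with $\Pe(\tau=t_1)=0$. Where the integrand is nonzero, we have $r<1/\lambda$ and $J=r|\dot J|\le Z^C/\lambda$. Lemmas~\ref{elem} and~\ref{upper} give, for all $\lambda>0$,
$$
\Gamma_\lambda(1,t_1)\le Z^C\sqrt{1+M}\ \One\{\tau>1\}.
$$
If $\tau>1$, then $-4K<\xi_0\le K_1$. Hence $Z\One\{\tau>1\}$ has all moments finite. By (\ref{mom}) and H\"older's inequality, the above bound is integrable. Dominated convergence in (\ref{avg}) now shows that $\lambda^{5/2}\Pe(\xi_0<-\lambda)\to\frac25C_-$, where
$$
C_-=\frac1{t_1-1}\,\E\big[|\dot J(\tau)|\,\Lambda;\ 1<\tau<t_1\big]<\infty .
$$
Finally, we apply (\ref{avg}), (\ref{ptw}) and Fatou's lemma on the time interval $[0,1]$. We obtain $C_-\ge\E[|\dot J(\tau)|\Lambda;\ \tau<1]$, which is positive by Lemma~\ref{lower}. \qed

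\section{The density and the inviscid limit}\label{dens}

\subsection{A monotonicity property}

\begin{lemm}\label{mono}
The law of $\xi_0$ has a locally Lipschitz density $Q$. The function
$$
W=B(\xi Q'-Q)+\xi^3Q
$$
has a version which is nonincreasing on $(-\infty,0)$ and nondecreasing on $(0,\infty)$.
\end{lemm}

\textbf{Proof.} Denote the law itself by $Q$. Let $g\in C_c^\infty(\R)$ be nonnegative, and put $\mathcal Lg=Bg''-\xi^2g'+\xi g$. We drop the event $S_t$ in (\ref{rep}) and apply It\^o's formula to $Jg(\xi)$, which vanishes near $\tau$. This gives
$$
0\le\E\int_0^{\min(t,\tau)}J(s)\,\mathcal Lg(\xi(s))\,ds .
$$
By Lemma~\ref{elem}, $\max_{[0,2]}|J|$ is integrable. This justifies omitting the martingale term, and allows us to divide by $t$ and let $t\to0$. We get $\E\,\mathcal Lg(\xi_0)\ge0$. Thus the distribution
$$
\mathfrak m=BQ''+(\xi^2Q)'+\xi Q
$$
is a nonnegative Radon measure. It follows that $BQ'+\xi^2Q$ is a locally bounded function. Hence $Q'$ is a Radon measure, so $Q$ is a locally bounded function, and then so is $Q'$. Finally, $W'=\xi\,\mathfrak m$. \qed

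\medskip
Put $Q_0(\xi)=\xi e^{-\xi^3/3B}$. For $\xi\ne0$ we have
\begin{equation}\label{quot}
(Q/Q_0)'=\frac{W(\xi)}{B\xi^2}\,e^{\xi^3/3B}.
\end{equation}

\subsection{Proof of Theorem~\ref{main}}

\textbf{The left tail.} By Theorem~\ref{tail}, as $L\to\infty$ the functions $Q_L(y)=L^{7/2}Q(Ly)$ converge to $C_-|y|^{-7/2}$ in the sense of distributions on $(-\infty,0)$. In the same sense,
$$
L^{1/2}W(Ly)=y^3Q_L+BL^{-3}(yQ_L'-Q_L)\longrightarrow-C_-|y|^{-1/2}.
$$
These functions are monotone and the limit is continuous, so the convergence is pointwise. Thus $W(\xi)\sim-C_-|\xi|^{-1/2}$ as $\xi\to-\infty$.

Since $Q$ is integrable, $Q/Q_0\to0$ along some sequence $\xi\to-\infty$. Integrating (\ref{quot}), we obtain
$$
Q(\xi)=\xi\int_{-\infty}^\xi\frac{W(y)}{By^2}\,e^{(y^3-\xi^3)/3B}dy\sim\frac{W(\xi)}{\xi^3},\qquad\xi\to-\infty .
$$
This proves (\ref{left}).

\textbf{The right tail.} Suppose that $W$ is positive at some point of $(0,\infty)$. By Lemma~\ref{mono} and (\ref{quot}), we then have $Q(\xi)\ge c\xi^{-3}$ for large $\xi$. This is impossible, since $\E(\xi_0^+)^2<\infty$ by (P2). So $Q/Q_0$ is nonincreasing on $(0,\infty)$ and has a finite limit $C_+\ge0$. It remains to prove that $C_+>0$.

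For $t\ge0$, Gaussian regression on $\beta$ gives $R(t,z)=\beta(t)\Pi(z)+R^\perp(t,z)$, where $R^\perp$ is independent of $\beta$ and
$$
\Pi(z)=\frac1{2B}\sum_{l\ge1}b_l^2(2\pi l)^2(1-\cos2\pi lz)\ge0 .
$$
By (\ref{surv}), $S_t$ is determined by $(\Psi,R^\perp,\beta)$. Since $\Pi\ge0$, it continues to hold when a nondecreasing function is added to $\beta$.

Let $\hat J$ be the Jacobi field built from $(-\xi_0,-\beta)$, and let $\hat\tau$ be its first positive zero. On $[0,\hat\tau)$, the function $\hat\xi=-(\log\hat J)^{\textstyle\cdot}$ satisfies $\hat\xi(0)=\xi_0$ and
$$
d\hat\xi=\hat\xi^2dt+d\beta=-\hat\xi^2dt+d\hat\beta,\qquad
\hat\beta(t)=\beta(t)+2\int_0^t\hat\xi^2ds .
$$
The Girsanov density under which $\hat\beta$ has the law of $\beta$ is
$$
\exp\Big(-\frac1B\int_0^t\hat\xi^2\,d\hat\xi\Big)=\hat J(t)^{-2}\exp\frac{\xi_0^3-\hat\xi(t)^3}{3B},
$$
where we used It\^o's formula. We apply Girsanov's theorem to (\ref{rep}), conditionally on $\F_0$ and $R^\perp$. We do so up to the exit time from $(-n,n)$, and then let $n\to\infty$. This replaces $(\beta,\xi,J)$ by $(\hat\beta,\hat\xi,1/\hat J)$. Take $g(\xi)=\xi^{-2}e^{\xi^3/3B}\One_{(\lambda,2\lambda)}(\xi)$. As $\hat\beta-\beta$ is nondecreasing, we find
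$$
\int_\lambda^{2\lambda}\frac Q{Q_0}\,\frac{d\xi}\xi\ge
\E\Big[\frac{e^{\xi_0^3/3B}}{\hat J(t)^3\,\hat\xi(t)^2};\ \lambda<\hat\xi(t)<2\lambda,\ S_t,\ t<\hat\tau\Big].
$$
As $t\uparrow\hat\tau<\infty$, we have $\hat J(t)\sim a(\hat\tau-t)$ for some random $a>0$, and $\hat\xi(t)\sim1/(\hat\tau-t)$. We integrate over $t\in[0,1]$ and let $\lambda\to\infty$. Fatou's lemma gives
\begin{equation}\label{Cplus}
C_+\ge\E\big[a^{-3}e^{\xi_0^3/3B};\ \hat\tau<1,\ S_t\text{ holds for all }t<\hat\tau\big].
\end{equation}

For any $L$, with positive probability $\Omega_*$ holds and
$$
\tilde F(t,z)=-L^2\kappa^{-2}t\cos\kappa z+G(t,z),\qquad\max_{t\in[0,1]}|G(t)|_{C^5}\le1 .
$$
The first term contributes $L^2\kappa^{-2}\int(1-\cos\kappa h)\,ds\ge0$ to $\A(h)$. If $h(t)=0$ and $t\le1$, then $|h|_\infty\le\sqrt t\,|\dot h|_2$ on $[0,t]$. So (\ref{good}) and (\ref{Tay}) give
$$
\Psi(h(0))+\A_{[0,t]}(h)\ge\big(\tfrac12-C\sqrt t\big)|\dot h|_2^2 .
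$$
Hence $S_t$ holds for all $t\le c$, with $c$ independent of $L$. On the other hand, as in Lemma~\ref{lower}, $L\hat\tau=\pi/2+O(1/L)$. Taking $L$ large, we see that the event in (\ref{Cplus}) has positive probability. This proves (\ref{right}). \qed

\subsection{Proof of Theorem~\ref{visc}}

Let $\nu\to0$ along a sequence. We first show that almost surely
\begin{equation}\label{limsup}
\limsup_{\nu\to0}u^\nu_x(0,0)\le\xi_0 .
\end{equation}
Fix an integer $T\geq1$. In Steps 1 and 2, constants $C,C'$ may depend on $\omega$ and $T$, but not on $\nu$.

\textbf{Step 1.} By (P2) and (\ref{Bur}), on $[-T,0]$ the functions $u^\nu-F_x$ are bounded in $BV$ and uniformly Lipschitz in time with values in $H^{-2}$. So they are equicontinuous in $L_1$, and (P1) gives
$$
\varepsilon=\max_{t\in[-T,0]}|u^\nu(t)-u(t)|_1\to0 .
$$
For $t\in[-T,0]$ we have $|\Psi_t(z)|\le Cz^2$. The upper bound follows from (P2). For the lower bound, we take $h\equiv z$ on $[t,0]$ in (\ref{back}) and use (\ref{Tay}) and (\ref{good}).

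Put $\sigma(t,x)=\sqrt{(x-\gamma(t))^2+\varepsilon+\nu}$. If $\sigma\le1$, the averages of $u^\nu(t)-\dot\gamma(t)$ over $[x-\sigma,x]$ and over $[x,x+\sigma]$ are $O(\sigma+\varepsilon/\sigma)=O(\sigma)$. Since $u^\nu_x\le C$, we get
\begin{equation}\label{cone}
|u^\nu(t,x)-\dot\gamma(t)|\le C\sigma(t,x),\qquad t\in[-T,0],\ x\in\R .
\end{equation}
For $\sigma\ge1$ this inequality follows directly from (P2).

\textbf{Step 2.} Subtracting $F(-T)$, we may assume that $F(-T)=0$. Let $\mathcal D=\partial_t+u^\nu\partial_x-\nu\partial_{xx}$, and consider
$$
v(t,x)=J(t)^2\big(u^\nu_x(t,x)-F_{xx}(t,x)-\xi(t)+F_{xx}(t,\gamma(t))\big).
$$
This function is $C^1$ in time. By (\ref{Bur}), (\ref{Ric}) and (\ref{int}),
\begin{align*}
J^{-2}\mathcal Dv={}&-(u^\nu_x-\xi)^2-2\xi\big(F_{xx}(t,x)-F_{xx}(t,\gamma)\big)\\
&-u^\nu F_{xxx}(t,x)+\dot\gamma F_{xxx}(t,\gamma)+\nu F_{xxxx}(t,x).
\end{align*}
So (\ref{cone}) gives $\mathcal Dv\le C\sigma$. Since $\nu\sigma_{xx}\le\nu/\sigma\le\sigma$, it also gives $\mathcal D\sigma\ge-C\sigma$. For large $C'$, the function $v-e^{C'(t+T)}\sigma$ is therefore a subsolution for $\mathcal D$, and it tends to $-\infty$ as $|x|\to\infty$. By the maximum principle,
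$$
u^\nu_x(0,0)-\xi_0=v(0,0)\le K_TJ(-T)^2+|J\dot J|(-T)+e^{C'T}\sqrt{\varepsilon+\nu}.
$$
We let $\nu\to0$, and then $T\to\infty$ using Lemma~\ref{decay}. This proves (\ref{limsup}).

\textbf{Step 3.} We now work at $t=0$. By homogeneity, almost surely $\limsup u^\nu_x\le u_x$ at almost every $x$. By (P2) and dominated convergence, $(u^\nu_x-u_x)^+\to0$ in $L_1(S^1)$.

The distributional derivative of $u$ is $u_x\,dx-\mathfrak s$, where $\mathfrak s$ is a nonnegative singular measure. Since $u^\nu\to u$, the nonnegative measures $(u_x-u^\nu_x)^+dx$ converge weakly to $\mathfrak s$. So their mass on any closed $\mathfrak s$-null set tends to $0$. There are such sets with Lebesgue measure arbitrarily close to $1$.

Hence, almost surely, $u^\nu_x\to u_x$ in measure on $S^1$. By homogeneity, $u^\nu_x(0,0)\to\xi_0$ in probability. The second assertion of the theorem follows from Theorem~\ref{tail}, since the law of $\xi_0$ has no atoms. \qed

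\end{document}
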